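\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,theorem,latexsym,a4wide}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{alg}[thm]{Algorithm}
{\theorembodyfont{\rmfamily} \newtheorem{exa}[thm]{Example}}
\newenvironment{pf}{\noindent{\bf Proof.}}{\hbox{}\hfill $\Box$\medskip}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Constructing Galois groups in subexponential quantum time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Assuming the generalized Riemann hypothesis, we give a quantum algorithm that
constructs the Galois group of any rational polynomial in time subexponential
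in its degree. The time is polynomial if the irreducible factors have bounded
degree. The main tool is a method for carrying a numbering of the roots from
one prime to another without constructing the splitting field.
\end{abstract}

\section{Introduction}

Many questions about algebraic groups and number fields come down to questions
about the roots $\alpha_1,\ldots,\alpha_n$ of a polynomial $f\in\Z[x]$. For
instance, Fieker and de Graaf \cite{fdg} obtain the algebraic hull of a matrix
Lie algebra from two tasks: deciding whether a polynomial expression in the
$\alpha_i$ is zero, and finding the integral dependencies among several such
expressions. They work with $p$-adic roots instead of the splitting field.
However, the precision with which they prove a relation is proportional to the
order of the Galois group $G$, and one of their algorithms takes the action of
$G$ on the roots as input. Finding this action efficiently is an old open
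problem (see \cite{lenstra}, \S 3).

Landau \cite{landau} computes $G$ in time polynomial in $|G|$, which can be
$n!$. Landau and Miller \cite{lm} decide in polynomial time whether $G$ is
solvable, but do not determine the group. Under the generalized Riemann
hypothesis (GRH), Arvind and Kurur \cite{ak} compute $|G|$ with a $\#$P oracle,
or with an NP oracle if $G$ is solvable, and they compute abelian Galois groups
in randomized polynomial time. The practical methods descend from
Stauduhar's \cite{stauduhar,fk}. We know of no algorithm, classical or quantum,
with a running time of $2^{o(n)}$. This is so even for solvable groups, and even
for products of polynomials of degree at most an arbitrary constant.

\begin{thm}\label{main}
Assume GRH. There is a quantum algorithm that, given a monic square free
$f\in\Z[x]$ of degree $n$ and size $\lambda$, returns with probability at least
$2/3$ a prime $\ell$, the roots of $f$ in an unramified extension of $\Q_\ell$,
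and generators of the Galois group of $f$ as permutations of these roots. Its
running time is
\begin{enumerate}
\item $\exp(O(n^{6/7}\log^2 n))\,\lambda^{O(1)}$ for every $f$,
\item $\exp(O(n^{2/3}\log n))\,\lambda^{O(1)}$ if the group is solvable,
\item $(n\cdot b!)^{O(b)}\lambda^{O(1)}$ if all irreducible factors of $f$ have
degree at most $b$.
\end{enumerate}
\end{thm}

Every rational polynomial is easily reduced to this form. The quantum computer
is used only to factor integers and to compute $S$-unit groups, so the theorem
can also be read as a classical randomized reduction to those two problems. We
do not obtain polynomial time in general, nor a subexponential classical
algorithm.

Frobenius elements at different primes are known only up to conjugacy, so they
cannot be multiplied. To multiply them we need numberings of the roots at the
various primes that come from one numbering in $\Qb$. We build these numberings
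one radical at a time. The difficult case is that of a radical which lies in
the field generated so far, but in no compositum of a few of the earlier fields.
The dependence is then expressed by saying that a certain torsor has a rational
point, and we must recognize one and the same point at all primes. We do this by
writing the torsor as a norm from an auxiliary abelian extension. In the norm,
the ambiguity of the local points cancels.

Several ideas are borrowed. Lemma \ref{kakeya} is a norm relation in the spirit
of \cite{bfhp}, and its proof follows the polynomial method for Kakeya sets
\cite{dvir,arsovski}. Trading the size of orbits against the index of a
subgroup, with a separate treatment of large alternating groups, is familiar
from graph isomorphism \cite{bl}. The production of $3$-cycles by commutators
goes back to Jordan and Bochert. Random conjugates were used for zero testing by
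Chen and Kao \cite{ck} and Bl\"omer \cite{blomer}.

Section \ref{sec:prelim} collects the results that we quote. Sections
\ref{sec:char} and \ref{sec:detect} contain the group theory, and Section
\ref{sec:aux} the auxiliary fields. In Section \ref{sec:small} we give an
algorithm for polynomials with small factors, and in Section \ref{sec:general}
we reduce the general case to it. Section \ref{sec:intdep} returns to the two
tasks of \cite{fdg}.

\section{Preliminaries}\label{sec:prelim}

We assume GRH for all Dedekind zeta functions. A number field is given by the
minimal polynomial of an integral primitive element. The following take
randomized time polynomial in the size of the input and the degree of the
resulting field \cite{landau,lm,lenstra}: factoring polynomials, forming
composita, intersections and normal closures, finding the automorphisms or a
maximal chain of subfields, and listing embeddings into unramified $\ell$-adic
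fields.

For a finite set $S$ of primes, $\Gamma_{E,S}$ is the Galois group of the
maximal extension of $E$ unramified at the finite places not above $S$. A
\emph{random embedding} consists of a uniformly chosen prime $\ell\leq X$ and an
embedding $\iota:\Qb\to\Qb_\ell$ chosen according to Haar measure. If
$\ell\notin S$ it has a Frobenius element $\sigma_\iota\in\Gamma_{\Q,S}$. We use
the effective Chebotarev theorem in the following form \cite{lo,serre}. If a
Galois extension of $\Q$ of degree $D$ is unramified outside $S$, and
$X\geq(2D+\sum_{\ell\in S}\log\ell)^c$ with $c$ an absolute constant, then
$\sigma_\iota$ restricts to any given automorphism with probability at least
$1/(2D)$. A union bound gives the next statement.

\begin{lem}\label{cheb}
Let $\sum_{\ell\in S}\log\ell\leq h$. Consider at most $2^h$ subsets of
$\Gamma_{\Q,S}$. Suppose that each has measure at least $1/h$ and is a union of
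cosets of an open normal subgroup of index at most $2^h$. Then for a suitable
$X=2^{O(h)}$, with probability at least $1-2^{-h}$, each of the subsets contains
the Frobenius element of one of $4h^2$ independent random embeddings.
\end{lem}

For a prime $p$ let $E(S,p)\subset E^*/E^{*p}$ consist of the classes whose
valuations outside $S$ are divisible by $p$. We use the same notation for
products of fields. The dimension of $E(S,p)$ is polynomial in the sizes of $E$
and $S$.

\begin{thm}[Biasse, Song]\label{quantum}
A basis of $E(S,p)$ can be computed by a quantum algorithm in time polynomial in
$p$ and the sizes of $E$ and $S$.
\end{thm}

Indeed, Shor's algorithm \cite{shor} gives the ring of integers. Add to $S$ all
primes up to $12\log^2|\mathrm{disc}\,E|$. The primes of $E$ above the new set
$S'$ generate the class group \cite{bach}, so $E(S',p)$ is spanned by $S'$-units.
By \cite{bs}, which builds on \cite{ehks}, generators of the $S'$-units are
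found in quantum polynomial time as power products of elements of polynomial
size. We reduce the exponents modulo $p$, and cut out $E(S,p)$ by valuations.
Linear dependencies among given elements of $E(S,p)$ are found from power
residue symbols at random primes, by Lemma \ref{cheb}.

All modules are finite-dimensional over $\F_p$. For a finite abelian group $C$
we write $M[C]=M\otimes\F_p[C]$, and $\eps:M[C]\to M$ for the augmentation.
Under Shapiro's isomorphism $\eps$ induces corestriction, and the diagonal map
$M\to M[C]$ induces restriction. Let $E$ be totally imaginary and contain
$\mu_p$, and let $p\in S$. Write $\Sha^i_S(E,M)$ for the classes in
$H^i(\Gamma_{E,S},M)$ that are trivial at all places above $S$. We need three
facts from \cite{nsw}, (7.2.6), (8.6.7) and (8.7.4).
\begin{itemize}
\item Over a completion of $E$, the groups $H^2(M)$ and $H^0(M^*)$ are dual.
\item $\Sha^2_S(E,M)$ and $\Sha^1_S(E,M^*)$ are dual, functorially in $M$.
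\item $\dim H^2(\Gamma_{E,S},M)\leq\dim H^1(\Gamma_{E,S},M)$, by the Euler
characteristic formula.
\end{itemize}

\section{Simple quotients of permutation groups}\label{sec:char}

Here we show that a simple quotient of a group with small orbits can be read off
from few orbits at a time. For a nonabelian quotient this is well known.

\begin{lem}\label{simple}
Let $Q$ map onto a nonabelian simple group. If finitely many normal subgroups
each map onto it, then so does their intersection.
\end{lem}

\begin{pf}
The intersection contains their iterated commutator, and the simple group is
perfect.
\end{pf}

\begin{lem}\label{local}
Let $Q\leq (S_b)^m$. Every homomorphism $\chi:Q\to\F_p$ is a sum of functions,
each of which depends on fewer than $b$ of the $m$ coordinates.
\end{lem}

\begin{pf}
Call such a sum \emph{local}. Let $P$ be a Sylow $p$-subgroup of $Q$, and choose
Sylow subgroups $P_j$ of $S_b$ with $P\leq\hat P=P_1\times\cdots\times P_m$. Let
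$I$ be the augmentation ideal of $\F_p[\hat P]$, and $D_w=\hat P\cap(1+I^w)$.
Since $I^b$ annihilates every module of dimension $b$, we have $D_b=1$.

Choose elements $x_1,\ldots,x_r\in P$ and $y_1,\ldots,y_s\in\hat P$ that
represent a homogeneous basis of $\bigoplus_w D_w/D_{w+1}$, where the $x_i$
represent a basis of $\bigoplus_w(P\cap D_w)/(P\cap D_{w+1})$. Each of these
elements has weight less than $b$. By Jennings' theorem
\cite{jennings,quillen}, the ordered monomials
$$\prod_i(x_i-1)^{u_i}\prod_j(y_j-1)^{v_j}\qquad(0\leq u_i,v_j<p)$$
of total weight at least $w$ form a basis of $I^w$. The monomials in the $x_i$
alone form a basis of $\F_p[P]$. So there is a left $\F_p[P]$-linear projection
$\Pi:\F_p[\hat P]\to\F_p[P]$ that kills the monomials involving some $y_j$. It
preserves the augmentation.

Extend $\chi$ linearly to $\F_p[P]$ and put $\hat\chi=\chi\circ\Pi$. Then
$\hat\chi(xg)=\chi(x)+\hat\chi(g)$ for $x\in P$, $g\in\hat P$. A monomial in the
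$x_i$ of weight at least $b$ has at least two factors, so $\chi$ kills it. Hence
$\hat\chi(I^b)=0$. For $g=(g_1,\ldots,g_m)\in\hat P$ we have
$g=\sum_J\prod_{j\in J}(g_j-1)$, and the terms with $|J|\geq b$ lie in $I^b$.
So $\hat\chi$ is local.

Coset representatives in each coordinate give a map $\pi:(S_b)^m\to\hat P$ with
$\pi(xg)=x\pi(g)$ for $x\in\hat P$. The function $\psi=\hat\chi\circ\pi$ is
local, and $\chi-\psi$ is constant on each coset $Pg$ in $Q$. Let $t$ run through
representatives of these cosets. Then $\sum_t(\chi-\psi)(tg)$ does not depend on
$g$, so $[Q:P]\,\chi(g)=\sum_t\psi(tg)$ up to a constant. The right hand side is
local, and $[Q:P]$ is prime to $p$.
\end{pf}

\begin{exa}
Let $Q$ consist of the $x\in(\Z/4\Z)^m$ with even sum, and let
$\chi(x)=\frac12\sum_i x_i\in\F_2$. This character depends on all $m$
coordinates, but it equals $\sum_i\lfloor x_i/2\rfloor+\sum_{i<j}x_ix_j$.
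\end{exa}

\section{Detecting cohomology classes}\label{sec:detect}

We say that $g$ \emph{detects} a class $x\in H^1(\Gamma,M)$ if
$x(g)\notin(g-1)M$. This does not depend on the cocycle chosen. A nonzero class
may be detected by very few elements.

\begin{exa}
Let $(a,c)\in\F_2^r\times\F_2$ act on $\F_2\oplus\F_2^r$ by
$(u,v)\mapsto(u+a\cdot v,v)$. The cocycle $x(a,c)=(c,0)$ is not a coboundary.
Of the $2^{r+1}$ elements of the group only $(0,1)$ detects it.
\end{exa}

We show that this cannot happen to a class whose corestriction along a suitable
abelian extension is nonzero. In this section $q=p^s$ with $s\geq1$.

\begin{lem}\label{kakeya}
Let $h$ act on $M$ with $h^q=1$, and let $C=(\Z/q\Z)^s$. If $u\in M[C]$ lies in
$(hc-1)M[C]$ for every $c\in C$, then $\eps(u)=0$.
\end{lem}

\begin{pf}
Suppose $\eps(u)\neq0$. Every module for $\Z/q\Z$ embeds in a free one, so we may
assume that $M=\F_p[X]/(X^q)$ with $h=1+X$. Let $\omega_1,\ldots,\omega_s$ be a
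basis of $\F_q$ over $\F_p$. Map $C$ to the units of $\F_q[t]/(t^q)$ by
$c\mapsto\gamma_c=\prod_i(1+\omega_it)^{c_i}$. This turns $u$ into an element
$u(X,t)$ of $\F_q[X,t]/(X^q,t^q)$ with $u(X,0)=\eps(u)\neq0$. Its nonzero
homogeneous part $u_d$ of lowest degree therefore has $d<q$.

By hypothesis $u(\gamma_c^{-1}-1,t)=0$ in $\F_q[t]/(t^q)$ for all $c$. Now
$\gamma_c^{-1}-1=\omega t+\cdots$, where $\omega=-\sum_i c_i\omega_i$ runs
through $\F_q$. The coefficient of $t^d$ gives $u_d(\omega,1)=0$ for all
$\omega\in\F_q$. This is impossible because $d<q$.
\end{pf}

\begin{prop}\label{detect}
Let a profinite group $\Gamma$ map onto $Q\times C$. Here $Q$ is a finite group
whose $p$-elements have order dividing $q$, and $C=(\Z/q\Z)^d$ with $d>s$. Let
$M$ be a $Q$-module. Let $U\subset Q$ be a nonempty set such that, for each
composition factor of $M$, a proportion at least $\delta$ of $U$ acts trivially
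on it. Let $x\in H^1(\Gamma,M[C])$ have nonzero image $\eps x\in H^1(\Gamma,M)$.
Then among the elements of $\Gamma$ with $Q$-component in $U$, a proportion at
least $\delta/(2|C|)$ detects $x$.
\end{prop}

\begin{pf}
Write $C=C'\times C''$ with $C'=(\Z/q\Z)^s$. Let $\bar x$ be the image of $x$ in
$H^1(\Gamma,M[C''])$, and let $\Gamma_0$ be the kernel of $\Gamma\to Q\times C$.

Suppose first that $\bar x$ vanishes on $\Gamma_0$. Then it is inflated from
$H^1(Q\times C,M[C''])\cong H^1(Q\times C',M)$, and $\eps x$ is inflated from
its corestriction to $Q\times C$. Every class on the direct factor $Q\times C'$
is a restriction, so this corestriction is a multiple of $|C''|$. Hence
$\eps x=0$, contrary to hypothesis.

So $\bar x(\Gamma_0)$ is a nonzero submodule of $M[C'']$. Let $V$ be an
irreducible submodule of it, and choose $\tau\in\Gamma_0$ with
$0\neq\bar x(\tau)\in V$. As $C''$ is a $p$-group, $V$ is a composition factor of
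$M$. Let $h\in U$ act trivially on $V$. The projection onto the fixed space of
the $p'$-part of $h$ commutes with $h$ and $C$, and it fixes $\bar x(\tau)$. We
apply Lemma \ref{kakeya} to the projection of $x(\tau)\in M[C''][C']$. It gives
$c\in C'$ with $x(\tau)\notin(hc-1)M[C]$. For $g\in\Gamma$ above $(h,c)$ we have
$x(\tau g)=x(\tau)+x(g)$, so one of $g$ and $\tau g$ detects $x$. Thus at least
half of the fibre above $(h,c)$ detects $x$.
\end{pf}

\section{Auxiliary fields}\label{sec:aux}

In this section and the next, $k$ is a Galois extension of $\Q$, and $f\in\Z[x]$
is monic and square free of degree $n$. The irreducible factors of $f$ over $k$
have degree at most $b$, where $b\geq2$. We are also given positive integers $t$
and $\Delta$. If $\lambda$ is the total size of $k$, $f$ and $\Delta$, then
\emph{polynomial} will mean polynomial in $t\lambda(n\cdot b!)^b$. We call an
event \emph{likely} if its probability is at least $0.99$.

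For a prime $p\leq b$ let $q_p$ be the least power of $p$ exceeding $b$, and let
$N=\prod_p q_p$. Put $F_0=k(\mu_N)$, and let $K$ be the splitting field of $f$
over $F_0$. Then $F_0$ is totally imaginary. The order of an element of
$\Gal(K/F_0)$ divides $N$ and is not divisible by any $q_p$.

Let $d=\lceil2\log_2b\rceil+1$, so that $d>\log_pq_p$. Choose abelian fields
$Z_0,Z_1,Z_2$ with groups $\Z/N\Z$, $(\Z/N\Z)^d$, $(\Z/N\Z)^d$. We compose them
from $2d+1$ cyclic fields whose conductors are distinct primes, of polynomial
magnitude and unramified in $K$. By factoring discriminants, find a square free
integer $a$ that is divisible by all primes ramified in $KZ_0Z_1$, and by one
prime unramified in $KZ_0Z_1Z_2$. Put
$$N'=(N\,[F_0:\Q])^4,\qquad\xi^{N'}=a,\qquad F_1=F_0(\xi),\qquad F=F_1Z_2.$$
Ramification shows that $K,Z_0,Z_1,Z_2,\Q(\xi)$ are linearly disjoint over $\Q$.
The field $FZ_0Z_1$ has polynomial size. Let $S_1$ be the set of primes that
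divide $aN'$ or ramify in $Z_2$.

An embedding $\iota:\Qb\to\Qb_\ell$ with $\ell\notin S_1$ is \emph{admissible}
if $\sigma_\iota$ fixes $F$ and restricts to a chosen generator of
$\Gal(Z_0/\Q)$. This depends only on $\ell$ and $\iota|_F$. By random search we
find an admissible $\iota_0$, at a prime $\ell_0\nmid\Delta$, and we use it to
regard $\Qb$ as a subfield of $\Qb_{\ell_0}$. From now on a field of polynomial
degree is given together with an $\ell_0$-adic approximation to its primitive
element. So it is a definite subfield of $\Qb$, and composita are unambiguous.

Let $K_1,K_2,\ldots$ be the splitting fields over $F$ of the irreducible factors
of $f$ over $F$. For each $i$ fix a tower from $F$ to $K_i$ in which each
extension $E'/E$ is Galois with simple group. We call $E'/E$ a \emph{step}, and
for this step we put
$$L=EK_1\cdots K_{i-1},\qquad Q=\Gal(LE'/E).$$
Either $E'\subset L$ or $E'\cap L=E$. The field $L$ is never constructed.

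Suppose now that the step is cyclic of order $p$. Fix $\zeta\in F$ of order $p$
and write $E'=E(\theta)$, with $\theta^p=\beta\in E$ and
$g\theta=\zeta^{\chi(g)}\theta$. For $J\subset\{1,\ldots,i-1\}$ with $|J|<b$ let
$E_J$ be the compositum of $E$ and the $K_j$ with $j\in J$. Put
$$R=E\times\prod_JE_J,\qquad Y=\mathrm{Hom}_E(R,\Qb),\qquad W=\F_p^Y.$$
These objects have polynomial size. Let $y_*\in Y$ be the projection on the first
factor, and $e_*\in W$ its indicator function. Let $e\in W$ be the indicator
function of the set of inclusions $E_J\to\Qb$. We define a cocycle on $Q$, a
submodule of $W$ and a quotient of $W$ by
$$z(g)=\chi(g)e_*+ge-e,\qquad A=\mathrm{span}\{z(g)\mid g\in Q\},\qquad M=W/A.$$
On each composition factor of $W$ the group $Q$ acts through some $\Gal(E_J/E)$,
so through a group of order at most $\kappa=(b!)^b$.

\begin{lem}\label{graph}
We have $E'\subset L$ if and only if $e_*\notin A$.
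\end{lem}

\begin{pf}
If $E'\not\subset L$, some $g$ fixes $L$ and has $\chi(g)\neq0$, so $e_*\in A$.
If $E'\subset L$, then $\chi$ is a character of $\Gal(L/E)\leq(S_b)^{i-1}$. Lemma
\ref{local} gives a linear form $\phi$ on $W$ with $\phi(e_*)=0$ and
$\chi(g)=\phi(ge)$ for all $g$. In particular $\phi(e)=0$. So the form
$w\mapsto w(y_*)-\phi(w)$ vanishes on $A$ but not on $e_*$.
\end{pf}

Let $C_0,C_1,C_2$ be the maximal $p$-quotients of the groups of $Z_0,Z_1,Z_2$,
and put $C=C_0\times C_1$. The next result says that $z$ is a norm.

\begin{prop}\label{lift}
Let $S$ consist of $S_1$ and a suitable polynomial number of random primes of
polynomial size. Then it is likely that $\ell_0\notin S$ and that, for every
cyclic step, the class of $z$ lies in the image of
$\eps:H^1(\Gamma_{E,S},A[C])\to H^1(\Gamma_{E,S},A)$.
\end{prop}

\begin{pf}
Let $B$ be the kernel of $A[C]\to A$. Put $E_0=E\cap K$ and $E_1=E_0(\xi)$, so
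that $E=E_1Z_2$. By linear disjointness, $z$ and the modules $A$, $B$ are already
defined over $E_0$. They are split by $KZ_0Z_1$, so they are unramified outside
$a$. Let $o\in H^2(\Gamma_{E_0,S},B)$ be the coboundary of $z$. We must show that
$o$ vanishes over $E$.

We first show that $o$ is locally trivial over $E_1$. At a finite place not
dividing $a$ it comes from $H^2(\hat\Z,B)=0$. Consider a place above a prime
$\ell\mid a$. Let $\mathcal E\subset\mathcal K$ be the completions of $E_0$ and
$KZ_0Z_1$. We claim that $p$ divides $[\mathcal K(\xi):\mathcal K]$.

If not, let $u$ be the $p$-part of $N'$. Taking norms shows that $a$ is a $u$-th
power in $\mathcal K$. So the Eisenstein polynomial $x^u-a$ splits in
$\mathcal K$, which is Galois over $\Q_\ell$. The Galois group of this polynomial
over $\Q_\ell$ has order divisible by $u$. It embeds in
$\Z/u\Z\rtimes(\Z/u\Z)^*$, so it has a subnormal series with at most three cyclic
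factors. Its exponent divides $N[F_0:\Q]$, whose $p$-part is $u^{1/4}>1$. This
gives $u\leq u^{3/4}$, and the claim follows.

Corestriction on $H^0(B^*)$ from $\mathcal E(\xi)$ to
$\mathcal E(\xi)\cap\mathcal K$ is multiplication by
$[\mathcal K(\xi):\mathcal K]$, so it is zero. By local duality, restriction on
$H^2(B)$ from $\mathcal E$ to $\mathcal E(\xi)$ is zero. Thus $o$ restricts to an
element of $\Sha^2_S(E_1,B)$.

It now suffices to show that the diagonal map
$\Sha^2_S(E_1,B)\to\Sha^2_S(E_1,B[C_2])$ is zero. By duality this means that
$\eps$ kills $\Sha^1_S(E_1,B^*[C_2])$. A class in this group is unramified
outside $S_1$, so it lies in
$$\mathcal X=\Sha^1_{S_1}(E_1,B^*[C_2]),$$
which does not depend on the random primes. The module $B[C_2]$ lies in the
permutation module $W'=W[C\times C_2]$. Therefore, with cohomology taken over
$\Gamma_{E_1,S_1}$,
$$\dim\mathcal X\leq\dim H^2(B[C_2])\leq\dim H^1(B[C_2])\leq\dim W'+\dim H^1(W').$$
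By Kummer theory $H^1(W')$ is the group $R''(S_1,p)$ of an \'etale algebra $R''$
of polynomial size. So $\dim\mathcal X$ is polynomial.

Let $x\in\mathcal X$ with $\eps x\neq0$. We apply Proposition \ref{detect} to
$\Gamma_{E_1,S_1}\to(Q\times C)\times C_2$, with $U=Q\times C$ and
$\delta=1/\kappa$. The elements that detect $x$ have measure at least
$1/(2\kappa|C_2|[E_1:\Q])$ in $\Gamma_{\Q,S_1}$. This set is defined by a Galois
extension of $\Q$ whose degree has polynomial logarithm. By Lemma \ref{cheb} it
is likely that every such $x$, for every step, is detected by a Frobenius element
at one of the random primes. Then $x\notin\Sha^1_S$, as required. Enlarging $X$
makes the occurrence of $\ell_0$ negligible.
\end{pf}

\section{An algorithm for small factors}\label{sec:small}

We fix $S$ as in Proposition \ref{lift}. For a cyclic step let $R'$ be the tensor
product of $R$ with the subfield of $Z_0Z_1$ that has group $C$. We identify
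$\mathrm{Hom}_E(R',\Qb)$ with $Y\times C$. Kummer theory gives
$$R(S,p)=H^1(\Gamma_{E,S},W),\qquad R'(S,p)=H^1(\Gamma_{E,S},W[C]),$$
and $\eps$ corresponds to the norm $\Nm:R'\to R$.

We need this at the level of torsors. A \emph{root} of $u\in R^*$ is a family
$r=(r_y)_{y\in Y}$ in $\Qb$ with $r_y^p=y(u)$. For two roots we write $r'-r=w\in W$
if $r'_y=\zeta^{w(y)}r_y$ for all $y$. The Galois group acts by
$(gr)_y=g(r_{g^{-1}y})$, and $g\mapsto gr-r$ represents the class of $u$. Roots of
elements of $R'^*$ are defined in the same way.

Put $\tilde\beta=(\beta,1,\ldots,1)\in R$. It has the root $r^\theta$ with
$r^\theta_{y_*}=\theta$ and $r^\theta_y=\zeta^{e(y)}$ for $y\neq y_*$. The cocycle
of this root is $z$. If $\Nm(u)=\tilde\beta\gamma^p$ and $r$ is a root of $u$,
then
$$(\Nm\,r)_y=y(\gamma)^{-1}\prod_{c\in C}r_{y,c}$$
defines a root of $\tilde\beta$, and $\Nm\,r'-\Nm\,r=\eps(r'-r)$.

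We work with a set $T$ of admissible embeddings, made up as follows.
\begin{itemize}
\item We draw a polynomial number of random embeddings, and keep those that are
admissible and have $\ell\notin S$.
\item We add $\iota_0$.
\item We add $\iota_0g_1,\ldots,\iota_0g_t$, where the $g_j$ are independent
random automorphisms of $\Qb$ that fix $Z_0Z_1Z_2(\xi)$. These embeddings are
admissible because $F_0$ is Galois over $\Q$.
\end{itemize}
For the moment $T$ is only a random variable. The algorithm will reveal the
restrictions of its elements to larger and larger fields. For a step $E'/E$, let
$\tau_\iota$ be the least positive power of $\sigma_\iota$ that fixes $E$. This
is the Frobenius element of $\iota$ over $E$.

\begin{lem}\label{good}
It is likely that the following hold for every cyclic step.
\begin{enumerate}
\item The $\tau_\iota$ with $\iota\in T$ generate $Q$.
\item Let $x\in H^1(\Gamma_{E,S},M[C])$ be the image of an element of $R'(S,p)$.
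If no $\tau_\iota$ detects $x$, then $x$ maps to zero in
$H^1(\Gamma_{E,S},M[C_0])$.
\end{enumerate}
\end{lem}

\begin{pf}
Consider the elements of $\Gamma_{\Q,S}$ that fix $E$ and restrict to the chosen
generator on $Z_0$. They have measure $1/(N[E:\Q])$, and they are equidistributed
in $Q$. At least half of them lie outside any given proper subgroup of $Q$. The
number of subgroups is at most $2^{(\log_2|Q|)^2}$.

Next let $x$ be as in 2., with nonzero image. We apply Proposition \ref{detect}
to the quotient $(Q\times\Gal(Z_0/\Q))\times C_1$ and the module $M[C_0]$. For
$U$ we take the elements whose second component is the chosen generator. Since
$C_0$ acts trivially on composition factors, we may take $\delta=1/\kappa$. So
a proportion at least $1/(2\kappa|C_1|)$ of the elements under consideration
detects $x$. The dimension of $R'(S,p)$ is polynomial. Both statements now follow
from Lemma \ref{cheb}.
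\end{pf}

\begin{alg}\label{algstep}
Let $E'/E$ be a step in $K_i$. Suppose that the conclusions of Proposition
\ref{lift} and Lemma \ref{good} hold, and that every $\iota\in T$ is known on
$K_1,\ldots,K_{i-1}$, $E$ and $Z_0Z_1$. In polynomial time we decide whether
$E'\subset L$ and, if so, find every $\iota\in T$ on $E'$.
\begin{enumerate}
\item If the step is not cyclic, look for $j<i$ with $E'\subset EK_j$. If there
is one, return the restrictions of the $\iota$ from $EK_j$ to $E'$. Otherwise
report $E'\not\subset L$.
\item If the step is cyclic, compute $A$ from the vectors $z(\tau_\iota)$ and the
action of the $\tau_\iota$ on $W$. If $e_*\in A$, report $E'\not\subset L$.
\item Compute $R'(S,p)$. By linear algebra find an element $u$ of it such that
$\Nm(u)=\tilde\beta\gamma^p$ for some $\gamma\in R^*$, and such that no
$\tau_\iota$ detects the image of $u$ in $H^1(\Gamma_{E,S},M[C])$.
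\item For each $\iota\in T$ find $\iota(r^\iota)$, where $r^\iota$ is a root of
$u$ with $\tau_\iota r^\iota-r^\iota\in A[C]$.
\item Put $w_0=\Nm\,r^{\iota_0}-r^\theta$. For each $\iota\in T$ return the value
of $\iota(\theta)$ for which $\Nm\,r^\iota-r^\theta\equiv w_0\pmod A$.
\end{enumerate}
\end{alg}

\begin{pf}
Step 1 is correct by Lemma \ref{simple}, applied to the subgroups of $\Gal(L/E)$
that fix the $K_j$.

We check that the other steps can be carried out. For $y\in Y\times C$ the map
$\iota\circ y$ is known. By applying the local Frobenius automorphism we get the
action of $\tau_\iota$ on $Y\times C$. The value $\chi(\tau_\iota)$ is a power
residue symbol of $\beta$. Every choice of $p$-th roots of the numbers
$\iota(y(u))$ is of the form $\iota(r)$ for a root $r$ of $u$. We do not know
$r$, but we can compute $\tau_\iota r-r$ and $\iota(\Nm\,r)$ from $\iota(r)$. All
of this takes place in the unramified extension of degree $N^2$ of $\Q_\ell$, and
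polynomial precision suffices.

By Lemma \ref{good}, $A$ is the smallest subspace that contains the
$z(\tau_\iota)$ and is stable under the $\tau_\iota$. So step 2 is correct by
Lemma \ref{graph}. In step 3 we use Theorem \ref{quantum}, and the conditions on
$u$ are affine linear. They have a solution, because Proposition \ref{lift} gives
a class with values in $A[C]$ whose norm is $z$, and such a class has image zero
in $H^1(\Gamma_{E,S},M[C])$. The second condition on $u$ says precisely that the
linear system in step 4 is solvable.

The main point is that $\Nm\,r^\iota$ does not depend on $\iota$ modulo $A$. Let
$\mathcal T$ be the set of roots of $u$ modulo the kernel of $W[C]\to M[C_0]$. It
is a torsor under $M[C_0]$. By Lemma \ref{good} its class is zero, so it has a
point $r^*$ fixed by $\Gamma_{E,S}$. The image of $r^\iota$ in $\mathcal T$ is
fixed by $\tau_\iota$. Hence so is $v=r^\iota-r^*\in M[C_0]$.

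Let $\nu$ be the order of $\sigma_\iota$ on $KF$. Then $\sigma_\iota^\nu$ is a
power of $\tau_\iota$, and it acts trivially on $M$. Since $\iota$ is admissible
and $q_p\nmid\nu$, it acts on $C_0$ as a nontrivial translation. So $v$, viewed
as a function $C_0\to M$, is constant on the cosets of a nontrivial $p$-group.
Therefore $\eps(v)=0$. This says that $\Nm\,r^\iota\equiv\Nm\,r^*\pmod A$ for
all $\iota$.

It follows that the congruence in step 5 holds for the true value of
$\iota(\theta)$. We know $w_0$ because $\iota_0$ is the inclusion. We know
$\iota(\Nm\,r^\iota)$, and all coordinates of $\iota(r^\theta)$ except
$\iota(\theta)$. Changing $\iota(\theta)$ changes the left hand side by a nonzero
multiple of $e_*\notin A$. So exactly one value satisfies the congruence.
\end{pf}

\begin{alg}\label{algsmall}
Let $k,f,t,\Delta$ be as in Section \ref{sec:aux}. In polynomial time we produce
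a prime $\ell_0\nmid\Delta$ and $t$ automorphisms of the splitting field of $f$
over $k$. They are given by their action on $k$ and on the $\ell_0$-adic roots of
$f$. Up to a statistical distance of $1/10$ they are independent and uniformly
distributed in the Galois group of this field over $\Q$.
\begin{enumerate}
\item Construct $F$, the $Z_j$, $\iota_0$, the steps and $S$.
\item Choose the primes of $T$, and the restrictions of the $\iota\in T$ to
$FZ_0Z_1$.
\item Run through the steps of $K_1$, then those of $K_2$, and so on, applying
Algorithm \ref{algstep}. Whenever it reports $E'\not\subset L$, extend each
$\iota\neq\iota_0$ from $E$ to $E'$ independently and uniformly at random.
\item Return the restrictions of $g_1,\ldots,g_t$.
\end{enumerate}
\end{alg}

\begin{pf}
If $E'\not\subset L$, then $E'$ is linearly disjoint from $LZ_0Z_1$ over $E$.
Given the restrictions of the $\iota\neq\iota_0$ to $LZ_0Z_1$, their extensions
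from $E$ to $E'$ are therefore independent and uniform. So we can couple the
choices in step 3 with the random set $T$. Provided that the likely events occur
and the subroutines succeed, every value computed is then the true one. The error
probability of the subroutines is made negligible by repetition. Finally, the
$g_j$ restrict to independent uniform elements of $\Gal(K/\Q)$, because $K$ is
linearly disjoint from $Z_0Z_1Z_2(\xi)$.
\end{pf}

A subgroup of $S_n$ is likely to be generated by $O(n\log n)$ random elements.
Taking $k=\Q$ we obtain 3.\ of Theorem \ref{main}.

\section{An algorithm for arbitrary polynomials}\label{sec:general}

Now $f$ is arbitrary. We look for a field $k$ of moderate degree over which the
factors of $f$ are small. Large alternating groups prevent this, so we first show
that they split off as explicit direct factors.

Fix $s\geq4$. Let $k$ be a field that contains the roots of unity of order at
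most $s$, and let $G$ be the Galois group of $f$ over $k$. A \emph{family} is a
set of roots of $f$, partitioned into $m>s^2$ blocks $B_1,\ldots,B_m$, such that
\begin{itemize}
\item $G$ permutes the blocks and induces $A_m$ on them,
\item the orbits on $B_i$ of the stabilizer of $B_i$ have size at most $s$,
\item the subgroup fixing all roots outside the family also induces $A_m$.
\end{itemize}

\begin{lem}\label{giant}
The blocks of a family can be identified with one set $B$ so that the following
hold for some $H\leq\mathrm{Sym}(B)$.
\begin{enumerate}
\item $G$ contains the perfect group
$\Sigma=\{(h_1,\ldots,h_m)\pi\in H\wr A_m\mid\prod_ih_i\in[H,H]\}$, acting
trivially outside the family.
\item The field $k'=k(B_1)\cap k(B_2)$ is Galois over $k$ and is fixed by
$\Sigma$. Over $k'$ the Galois group acts on the family as a subgroup of
$H\wr A_m$.
\end{enumerate}
\end{lem}

\begin{pf}
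Let $r$ be a prime with $s<r\leq2s$. Any $r$-cycle on the blocks is induced by an
$r$-element that is trivial outside the family. As $r>s$, this element is trivial
on the blocks that it fixes. Take two such elements $g,g'$ whose cycles share
only the block $B_i$. Their commutator is the product of the $3$-cycles
$(x,gx,g'x)$ with $x\in B_i$. So on any three blocks there is an element of order
$3$ that permutes them and fixes all other roots. Call such an element
\emph{rigid}.

Let $t_3$ be rigid and induce $(1,2,3)$. By conjugating it with rigid elements
that avoid $B_1$ and $B_2$, we get rigid elements $t_j$ that induce $(1,2,j)$ and
agree on $B_1$. Identify $B=B_1$ with $B_2$ by $t_3$, and with $B_j$ by $t_j^2$.
The $t_j$ then generate the standard copy of $A_m$ in $\mathrm{Sym}(B)\wr A_m$.
Hence $G=G_0\rtimes A_m$, where $G_0$ fixes every block.

Write $g_i$ for the action of $g\in G_0$ on $B_i$, and let $\hat H$ be the group
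of all $g_1$. Let $H$ be generated by all $g_ig_j^{-1}$. It is normal in
$\hat H$, because $g_i(g'_ig_j'^{-1})g_j^{-1}=(gg')_i(gg')_j^{-1}$. The commutator
of $g$ with a standard $3$-cycle on $\{1,2,3\}$ is supported on these three
blocks, and has first coordinate $g_1g_2^{-1}$ for one of the two orientations.
So each $h\in H$ is the first coordinate of an element supported on
$B_1\cup B_2\cup B_3$. Its commutator with a $3$-cycle on $\{1,4,5\}$ has two
coordinates $h$ and $h^{-1}$ and is trivial elsewhere. Such pairs and $A_m$
generate $\Sigma$. Each pair is a commutator of another pair with a $3$-cycle, so
$\Sigma$ is perfect.

The map $g\pi\mapsto g_1H$ is a homomorphism $G\to\hat H/H$. Its kernel $G_H$
acts on the family through $H\wr A_m$. The pointwise stabilizers $U_1,U_2$ of
$B_1,B_2$ lie in $G_H$. The group that they generate contains $A_m$ and a pair in
positions $3,4$ for each $h$, so it contains $\Sigma$. Also $G_H=\Sigma U_1$.
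Hence $G_H=\langle U_1,U_2\rangle$, and its fixed field is $k'$.
\end{pf}

Put $\tilde E=k(B_1)$, and let $k(\eta)\subset\tilde E$ be the fixed field of the
stabilizer of $B_1$. Then $\Gal(\tilde E/k'(\eta))=H$. Let $\psi$ run through a
basis of the character group of $H$, and let $e_\psi$ be its order. Choose
$0\neq\theta_\psi\in\tilde E$ with $h\theta_\psi=\psi(h)\theta_\psi$ for $h\in H$.
Let $\Theta_\psi$ be an $e_\psi$-th root of the norm of $\theta_\psi^{e_\psi}$
from $k'(\eta)$ to $k'$, and let $k''$ be generated over $k'$ by the
$\Theta_\psi$. Let $\delta\in k$ be a square root of the discriminant of $\eta$
over $k$. Given an embedding $j$ of $k''$, we call a tuple
$(\phi_1,\ldots,\phi_m)$ of embeddings of $\tilde E$ extending $j|_{k'}$
\emph{adapted to $j$} if
$$\prod_{i<i'}(\phi_i\eta-\phi_{i'}\eta)=j(\delta)\qquad\text{and}\qquad
\prod_i\phi_i(\theta_\psi)=j(\Theta_\psi)\ \text{ for all }\psi.$$

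\begin{lem}\label{adapted}
The field $k''$ is the largest abelian extension of $k'$ in the field generated
by the family, and $[k'':k]\leq|B|!$. Over $k''$ the Galois group acts on the
family as $\Sigma$, and it permutes the tuples adapted to the inclusion
transitively.
\end{lem}

\begin{pf}
The tuples with distinct values $\phi_i\eta$ form a torsor under $H\wr S_m$. An
element $(h_1,\ldots,h_m)\pi$ multiplies the two products above by the sign of
$\pi$ and by $\psi(\prod_i h_i)$. So there are exactly $|\Sigma|$ adapted tuples.
For the same reason $k''$ is the fixed field of the kernel of the map
$G_H\to H/[H,H]$ given by $\prod_i h_i$. This kernel acts on the family as the
perfect group $\Sigma$, which gives the description of $k''$ and the bound.
Finally, $\Sigma$ acts freely on the adapted tuples, hence transitively.
\end{pf}

These fields can be computed in time polynomial in $|B|!$ and the sizes of $k$
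and $f$. To sample a uniformly random adapted tuple, choose a random tuple of the
right parity. Then correct $\phi_m$ by a random element of $H$ among those that
make the second product right.

\begin{alg}\label{alggen}
Let $f\in\Z[x]$ be monic and square free of degree $n$, and let
$s=\max(4,\lceil n^{1/7}\rceil)$. We obtain generators of the Galois group of $f$
within the time stated in 1.\ of Theorem \ref{main}.
\begin{enumerate}
\item For each irreducible factor of $f$, with root $\alpha$, find a maximal
chain $\Q=E_0\subset E_1\subset\cdots\subset\Q(\alpha)$. Put
$d_j=[\Q(\alpha):E_j]$, and let $P_j$ be the primitive group of $E_{j+1}/E_j$.
Stop at the first $j$ with $d_j\leq s^2$ or $|P_j|>50\,n^{d_j/s}$. The fields
$E_j$ and $E_{j+1}$ partition the roots of the factor into \emph{pieces} and, if
$d_j>s^2$, the pieces into \emph{cells}.
\item Let $k$ be generated by the conjugates of these $E_j$ and the roots of
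unity of order at most $s$. For each piece with more than $s^2$ cells, also
adjoin the square root of the discriminant of the action on its cells.
\item Call a piece \emph{large} if it has $m>s^2$ cells and the Galois group $G$
over $k$ induces $A_m$ on them. Unite the large pieces with equivalent actions
on cells, taking unions of corresponding cells as blocks. For each of the
resulting families compute $k''$. Let $k_1$ be the compositum of $k$ and these
fields.
\item Let $f_1$ be the factor of $f$ whose roots lie in no large piece. Apply
Algorithm \ref{algsmall} to $k_1$ and $f_1$, with $b=s^3$, $t=O(n\log n)$ and
$\Delta=|\mathrm{disc}\,f|$.
\item For each family fix a tuple $(\phi_i)$ adapted to an embedding
$j:k''\to k_1\subset\Qb_{\ell_0}$ over $k$. Extend each automorphism $g$ from
step 4 to the family by sending $(\phi_i)$ to a random tuple adapted to
$g\circ j$. Return the resulting permutations.
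\end{enumerate}
\end{alg}

\begin{pf}
The condition on $|P_j|$ is tested by adjoining roots until the bound is
exceeded. A primitive group of degree $m$ that does not contain $A_m$ has order
less than $50\,m^{\sqrt m}$ \cite{maroti}. Suppose that we stop with $d_j>s^2$,
and put $m=d_j/d_{j+1}$. Then $\sqrt m<d_j/s$, so $P_j$ contains $A_m$. Moreover
$m^m>n^{d_j/s}$, so the cells have size $d_j/m<s$.

A level $i$ before the stopping level contributes at most
$|P_i|^{[E_i:\Q]}\leq(50n)^{\deg\alpha/s}$ to the degree of the normal closure of
$E_j$. There are at most $\log_2n$ levels. Hence $k$ is Galois over $\Q$, of
degree $\exp(O((n/s)\log^2n))$.

The group $G$ preserves every piece and is normal in the Galois group over $\Q$.
On a piece with $m>s^2$ cells it therefore induces $A_m$ or the trivial group,
and factoring over $k$ tells which. So on a piece that is not large the orbits of
$G$ have size at most $s^3$. Two large pieces have equivalent actions if and only
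if the fields of their cells are isomorphic over $k$.

We check that step 3 yields families. The first two conditions are clear. Let
$\pi:G\to A_m$ be the action on the blocks, and suppose that it factors through
the action on a piece. That piece has more than $s^2$ roots, so its cells have
size less than $s$. The kernel of the action on the cells has no composition
factor $A_m$, so $\pi$ factors through the action on the cells. Hence there are
$m$ cells, and the two actions are equivalent because $m>6$. So for every piece
outside the family, the kernel of the action on that piece maps onto $A_m$. Lemma
\ref{simple} gives the third condition.

The Galois group over $\Q$ permutes the families, and Lemma \ref{adapted}
describes $k''$ independently of all choices. So $k_1$ is Galois over $\Q$, and
$f_1\in\Z[x]$. The sum of the numbers $|B|$ over all families is at most
$n/s^2$, whence $[k_1:k]\leq n^{n/s^2}$.

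Each group $\Sigma$ fixes $k_1$ and all roots outside its family. By Lemma
\ref{adapted}, the Galois group of $f$ over $k_1$ is thus the direct product of
that of $f_1$ and the groups $\Sigma$. Consider a uniform automorphism, given its
action on $k_1$ and on the roots of $f_1$. The images of the chosen tuples are
then independent, and each is uniform among the tuples adapted to $g\circ j$. So
step 5 returns $t$ independent uniform elements of the Galois group of $f$, up to
the error in step 4.

The roots of $f$ lie in an unramified extension of $\Q_{\ell_0}$ whose degree is
the order of a permutation in $S_n$, which is $\exp(O(\sqrt{n\log n}))$. Step 4
takes time polynomial in $\lambda$, $[k_1:\Q]$ and
$(n\cdot b!)^b=\exp(O(s^6\log n))$. With our choice of $s$ the total is
$\exp(O(n^{6/7}\log^2n))\,\lambda^{O(1)}$.
\end{pf}

It remains to prove 2.\ of Theorem \ref{main}. If the group is solvable, which
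can be tested by \cite{lm}, then $|P_j|\leq n^4$ for all $j$ \cite{palfy}. We put
$b=\lceil n^{1/3}\rceil$ and stop each chain at the first $j$ with $d_j\leq b$.
The degrees $[E_i:\Q]$ with $i<j$ add up to at most $2\deg\alpha/b$. So the
conjugates of the $E_j$ generate a field $k$ of degree at most $n^{8n/b}$, and
Algorithm \ref{algsmall} applies to $k$ and $f$ directly. This completes the
proof of Theorem \ref{main}.

\section{Integral dependencies of roots}\label{sec:intdep}

Once the Galois action is known, the factor $|G|$ in the precision used in
\cite{fdg}, \S 6, is no longer needed. The next result solves the second task
described in the introduction, and the first task is the case $r=1$.

\begin{cor}
Suppose that we are given the output of Theorem \ref{main}, with roots
$\alpha_1,\ldots,\alpha_n$, and polynomials $g_1,\ldots,g_r\in\Z[X_1,\ldots,X_n]$.
Let $M\geq2$ bound the absolute values of all conjugates of the numbers
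$\gamma_j=g_j(\alpha_1,\ldots,\alpha_n)$. Then a basis of
$$\Lambda=\{e\in\Z^r\mid\textstyle\sum_je_j\gamma_j=0\}$$
can be found, with bounded error, in classical randomized time polynomial in
$\log M$ and the size of the data.
\end{cor}

\begin{pf}
By \cite{fdg}, \S 6, the lattice $\Lambda$ has a basis with entries at most
$(rM)^{r-1}$ in absolute value. Put $D=2^rr(rM)^{r-1}$. Let $e\notin\Lambda$ have
length at most $D$, and put $x=\sum_je_j\gamma_j$. The product of the $\sigma x$
over $\sigma\in G$ is a nonzero integer of absolute value at most $(rDM)^{|G|}$.
So for at least half of the $\sigma$, the $\ell$-adic valuation of $\sigma x$ is
less than $h=\lceil2\log_2(rDM)\rceil+1$.

Choose $\lceil r\log_2(3D)\rceil+7$ random elements $\sigma\in G$. Let
$\Lambda'\supset\Lambda$ be the lattice of all $e$ with
$\sum_je_j\,\sigma\gamma_j\equiv0\pmod{\ell^h}$ for each of them. It is likely
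that every vector in $\Lambda'$ of length at most $D$ lies in $\Lambda$. In an
LLL-reduced basis of $\Lambda'$, the first $\mathrm{rank}\,\Lambda$ vectors have
length at most $D$ \cite{lll}. They lie in $\Lambda$ and are part of a basis of
$\Lambda'$, so they form a basis of $\Lambda$. The other basis vectors are longer
than $D$.
\end{pf}

\end{document}
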